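\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem*{maintheo}{Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\B}{\mathbb B}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textsl{#1.}}

\begin{document}

\title[Self-duality and Ricci curvature]{Self-dual and Bach-flat four-manifolds\\ with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

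\begin{abstract}
C.~LeBrun, S.~Nayatani and T.~Nitta asked whether $n\CP^2$ carries self-dual metrics of positive Ricci curvature for $n\geq 4$. For large $n$, we answer in the negative for all of LeBrun's conformal classes, and for all conformal classes with a given positive lower bound on the Yamabe constant. The second answer comes from a bound on the second Betti number of non-collapsed Bach-flat manifolds, which needs only a lower bound on Ricci curvature. It also removes the hypothesis on the Weyl tensor from a finiteness theorem of S.-Y.~A.~Chang, J.~Qing and P.~Yang.
\end{abstract}

\maketitle

This paper deals with the topology of closed self-dual four-manifolds of positive Ricci curvature. Such a manifold is homeomorphic to a connected sum $n\CP^2$ \cite[Proposition 1.1]{LNN}, and neither condition taken alone restricts $n$. C.~LeBrun \cite{L} attached a self-dual conformal class of positive scalar curvature on $n\CP^2$ to every set of $n$ points in hyperbolic space. G.~Perelman \cite{P} built metrics of positive Ricci curvature on $n\CP^2$ with volume bounded below and diameter bounded above independently of $n$.

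C.~LeBrun, S.~Nayatani and T.~Nitta \cite{LNN} achieved both conditions for $n=2$ and $3$ by choosing a conformal factor in LeBrun's classes, and asked what happens for $n\geq 4$. Stronger pinching conditions on the Ricci tensor force $n\leq 3$, see P.~Gauduchon \cite{Ga} and \cite{LNN}. We know of no earlier bound on $n$ under positivity alone, even for the whole of LeBrun's family.

Self-dual metrics and Einstein metrics are Bach-flat, that is, critical for the $L^2$ norm of the Weyl tensor $W$. The compactness theory of Bach-flat metrics, due to G.~Tian and J.~Viaclovsky \cite{TV1,TV2} and M.~Anderson \cite{A2}, assumes an $L^2$ bound on the curvature. So does the finiteness theorem of S.-Y.~A.~Chang, J.~Qing and P.~Yang \cite{CQY}. On a self-dual $n\CP^2$ this amounts to assuming that $n$ is bounded. J.~Cheeger and A.~Naber \cite{CN} obtained finiteness for non-collapsed four-manifolds without such an assumption, but with a two-sided bound on the Ricci tensor.

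Our aim is to bound the topology with a lower Ricci bound only. Write $\mathcal Y(M,g)$ for the Yamabe constant of the conformal class of $g$.

\begin{maintheo}
Let $(M,g)$ be a closed, connected, oriented, Bach-flat four-manifold.

\textup{1.} If $g$ lies in one of \emph{LeBrun's conformal classes} and $\Ric\geq 0$, then $b_2(M)$ is bounded by a \emph{universal} constant.

\textup{2.} If $\Ric>0$ and $\mathcal Y(M,g)\geq y>0$, then $b_2(M)$ is bounded in terms of $y$.

\textup{3.} If $\Ric\geq -3$, $\vol M\geq v>0$ and $\diam M\leq D$, then $b_2(M)$ is bounded in terms of $v$ and $D$.
\end{maintheo}

The first statement settles the question of \cite{LNN} for large $n$ in the family from which its examples come, whatever the position of the points and whatever the conformal factor. The other two settle it for large $n$, without any symmetry, as long as the metrics do not collapse. This falls short of a complete answer. We do not exclude self-dual metrics of positive Ricci curvature outside LeBrun's family with $n\to\infty$, but $\mathcal Y$ and $\vol/\diam^4$ would both have to tend to zero along them. Our constants are not explicit.

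The second statement also applies to the conformal invariant
\[ \mathcal K(M,g)=\int_M\Big(\frac1{24}\Scal^2-\frac12|\Ric_0|^2\Big). \]
The following was proved in \cite{CQY} with the additional hypothesis $\int|W|^2\leq\Lambda$.

\begin{maincor}
For each $a>0$, the closed, connected, oriented, Bach-flat four-manifolds with $\mathcal Y>0$ and $\mathcal K\geq a$ have finitely many diffeomorphism types.
\end{maincor}

Our starting point is the method by which G.~Carron and M.~Herzlich \cite{CH} classified conformally flat manifolds of nonnegative Ricci curvature. The Ricci tensor is concave in the conformal factor, so its sign survives averaging and gives ordinary differential inequalities, which can then be used around every centre. A general LeBrun metric does not have the symmetries that this seems to require. But the logarithm of the harmonic function defining it satisfies a convex equation, and can be averaged together with the conformal factor. This gives the first statement. For the other two we blow up until a product appears, and conclude, as in \cite{CH}, from the fact that a nonnegative concave function on a line is constant.

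\section{LeBrun metrics\\ with nonnegative Ricci curvature}

This section proves the first statement. All its constants are universal. Throughout the paper, $\Delta$ is the trace of the Hessian.

\step{The ansatz}
We follow \cite{L,LNN}. Let $P$ be a set of $n$ points in hyperbolic space $(\Hy^3,h)$, let $r_p$ be the distance to $p$, and put
\[ V=1+\sum_{p\in P}\frac1{e^{2r_p}-1},\qquad \ell=\log V,\qquad g_0=Vh+V^{-1}\theta^2 . \]
Here $\theta$ is a connection of curvature $*dV$ on a circle bundle over $\Hy^3\setminus P$. One obtains $M=n\CP^2$ by adding a fixed point of the circle action over each point of $P$, and a fixed two-sphere over $\partial\Hy^3$. The conformal class of $g_0$ extends to $M$. In any upper half-space model, with coordinates $(x,z)\in\R^2\times(0,\infty)$, the metric $z^2g_0$ extends smoothly across $\{z=0\}$. Invariant smooth functions are there smooth functions of $(x,z^2)$.

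For any metric $g_*$ in dimension four, the Ricci tensor of $e^{-2u}g_*$ is
\[ \Ric_{g_*}+2\nabla du+(\Delta u)\,g_*-2\big(|du|^2g_*-du\otimes du\big), \]
and its value on a given vector is concave in $u$. Take $g_*$ smooth on $M$ and invariant, and average $u$ over the circle. We see that if the class contains a metric with $\Ric\geq0$, it contains an invariant one. We write this metric as $g=e^{-2u}g_0$, where $u$ is now a function on $\Hy^3$.

By \cite[Proposition 2.3]{LNN}, the Ricci tensor of $g$ on horizontal vectors is
\begin{equation}\label{ric}
\big(\Delta u-2-2|du|^2+\langle du,d\ell\rangle\big)h+2\nabla du+2\,du\otimes du-du\otimes d\ell-d\ell\otimes du,
\end{equation}
all operations being those of $h$. The sign of the scalar curvature and the harmonicity of $V$ read
\begin{equation}\label{scal}
\Delta u\geq 1+|du|^2,\qquad \Delta\ell=-|d\ell|^2 .
\end{equation}
Near $p\in P$ one has $du=O(1)$, $|\nabla du|+|d\ell|=O(r_p^{-1})$ and $\nabla d\ell=O(r_p^{-2})$. Hence $P$ contributes nothing to the integrations by parts below, and the mean values that we differentiate are locally absolutely continuous.

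\step{Averaging over spheres}
The first lemma says that $V$ cannot be large on average.

\begin{lem}\label{spheres}
The mean value of $\ell$ on any sphere of radius $R\geq1$ in $\Hy^3$ is at most $CR^{-1/2}$.
\end{lem}

\begin{proof}
Let $r$ be the distance to the centre and $c=\coth r$. Denote by a bar the mean over the sphere of radius $r$, and put $a=\bar u'$ and $b=-\bar\ell'$. As $r\to\infty$, we have $a\to1$, $b\to0$ and $\bar\ell\to0$. From \eqref{scal},
\begin{equation}\label{ab}
a'+2ca\geq 1+a^2,\qquad b'+2cb=\overline{|d\ell|^2}.
\end{equation}
Thus $a\sinh^2r$ and $b\sinh^2r$ are nondecreasing, and $a,b\geq0$. Moreover $a\leq 2c$, since otherwise the first inequality would make $a$ blow up at a finite radius.

Let the index $T$ refer to the directions tangent to the spheres. Half the tangential trace of \eqref{ric} is
\[ -2+u_{rr}+4cu_r+2\Delta_Tu-|d_Tu|^2-2u_r^2+u_r\ell_r\ \geq\ 0 . \]
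We set $q=1-u_r$ and average, which gives
\[ 0\leq a'+4(c-1)a-2\,\overline{q^2}-b-\overline{q\,\ell_r}. \]
By \eqref{ab}, $-\overline{q\,\ell_r}\leq\overline{q^2}+\frac14(b'+2cb)$. Also $\overline{q^2}\geq(1-a)^2$, and $1-c/2\geq1/3$ for $r\geq1$. Therefore
\[ (1-a)^2+\frac b3\leq\Big(a+\frac b4\Big)'+Ce^{-2r}\qquad(r\geq1), \]
and integration yields
\begin{equation}\label{int}
\int_R^\infty(1-a)^2\,dr+\frac13\,\bar\ell(R)\leq 1-a(R)+Ce^{-2R}.
\end{equation}
With $R=1$, this bounds $\bar\ell(1)$ and $\int_1^\infty(1-a)^2$. For $R\geq2$ there is then some $R'\in[R/2,R]$ with $|1-a(R')|\leq CR^{-1/2}$. We apply \eqref{int} at $R'$ and use that $\bar\ell$ is nonincreasing.
\end{proof}

Two consequences will be needed. First, a closed ball of radius $1$ contains at most $N_0$ points of $P$, because each of them adds at least $(e^4-1)^{-1}$ to $V$ on its boundary. Secondly,
\begin{equation}\label{cost}
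\int_{B(p,2)}\big|d(V^{-1/6})\big|^2\geq c_0>0\qquad\text{for every }p\in P .
\end{equation}
Indeed, by Jensen's inequality the mean of $V^{-1/6}$ on $\{1\leq r_p\leq2\}$ is at least a positive constant. On a ball around $p$ of small universal radius, $V^{-1/6}\leq(e^{2r_p}-1)^{1/6}$ is less than half of this constant. The Poincar\'e inequality gives \eqref{cost}.

\step{Averaging over planes}
Take any geodesic of $\Hy^3$ as the vertical axis of a half-space model, and put
\[ t=\log|(x,z)|,\qquad \zeta=ze^{-t},\qquad F=-u-\log\zeta . \]
Regarding $z$ as the radius in a second factor $\R^2$, we view $F$ and $\ell$ as functions on $\R^4\setminus\{0\}=\R\times\Sp^3$. They are smooth across $\{\zeta=0\}$. From now on norms refer to the metric $dt^2+g_{\Sp^3}$, a dot stands for $\partial_t$, the index $S$ refers to $\Sp^3$, and a bar is the mean over $\{t\}\times\Sp^3$.

\begin{lem}\label{mono}
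The function $m(t)=\overline{V^{-1/3}(\dot F+\dot\ell/6)}$ tends to $1$ at $-\infty$ and to $-1$ at $+\infty$, and
\[ -3\dot m\ \geq\ \overline{V^{-1/3}\big(|d_SF|^2+\tfrac29|d\ell|^2\big)} . \]
\end{lem}

\begin{proof}
The functions $F-t$ and $V$ are smooth at the origin of $\R^4$, where $V=1$. This gives the first limit, and an inversion gives the second.

The terms of \eqref{ric} that do not involve $\ell$ are those of the Ricci tensor of $e^{2F}(dt^2+g_{\Sp^3})$. Evaluating on $\partial_t$, we get
\[ 0\leq-3\ddot F-\Delta_SF-2|d_SF|^2+\dot F\dot\ell-\langle d_SF,d_S\ell\rangle-\langle d\log\zeta,d\ell\rangle . \]
On the cylinder, the second equation of \eqref{scal} becomes
\[ 2\langle d\log\zeta,d\ell\rangle=\ddot\ell+\Delta_S\ell+|d\ell|^2 . \]
We substitute this, multiply by $V^{-1/3}=e^{-\ell/3}$, and integrate by parts on $\Sp^3$. The result is
\[ 0\leq-3\dot m-\overline{V^{-1/3}\big(2|d_SF|^2+\tfrac43\langle d_SF,d_S\ell\rangle+\tfrac23|d\ell|^2\big)} . \]
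It remains to note that $\frac43|d_SF|\,|d\ell|\leq|d_SF|^2+\frac49|d\ell|^2$.
\end{proof}

If $p\in P$ lies on the geodesic, \eqref{cost} and Lemma \ref{mono} show that
\begin{equation}\label{drop}
m\big(t(p)+2\big)\leq 1-c_1
\end{equation}
for some $c_1>0$. In fact every point of $P$ makes $m$ drop, however far from the geodesic it lies.

\begin{lem}\label{far}
There are $L,\delta>0$ such that $m(t(p)-L)-m(t(p)+L)\geq\delta$ for every geodesic and every $p\in P$.
\end{lem}

\begin{proof}
Otherwise there is a sequence of configurations and metrics, with points $p_i=(x_i,z_i)\in P_i$, such that $t(p_i)=0$ and $m_i(-i)-m_i(i)\to0$. We pass to subsequences freely, so that $m_i$ tends locally uniformly to a constant $\mu\in[-1,1]$.

By Lemma \ref{mono}, $d(V_i^{-1/6})$ and $V_i^{-1/6}d_SF_i$ tend to zero in $L^2_{\rm loc}(\R\times\Sp^3)$. Hence $V_i^{-1/6}$ tends in $L^2_{\rm loc}$ to a constant in $[0,1]$. Lemma \ref{spheres}, applied with large radii, shows that this constant is $1$.

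The first inequality of \eqref{scal} reads $\ddot F_i+\Delta_SF_i+|dF_i|^2\leq1$. Testing it with the square of a cut-off function bounds $dF_i$ in $L^2_{\rm loc}$. After adding constants, $F_i$ converges weakly in $W^{1,2}_{\rm loc}$. The limit satisfies $d_SF=0$ and $\dot F=\mu$, so we may take it to be $\mu t$.

By \eqref{cost}, the points $p_i$ leave every compact subset of $\Hy^3$. Thus $z_i\to0$ and $|x_i|\to1$. We now change the geodesic and use the vertical line through $p_i$. The corresponding functions are
\[ t'=\log|(x-x_i,z)|,\qquad F_i'=t'+(F_i-t), \]
and we call $m_i'$ the function of Lemma \ref{mono}. The weak limit $(\mu-1)t$ of $F_i-t$ has bounded Euclidean gradient near the unit sphere of $\R^4$. Therefore, for each fixed $\tau\leq-3$,
\[ \liminf_{i\to\infty}\int_\tau^{\tau+1}m_i'\,dt'\geq1-Ce^{\tau}. \]
But $t'(p_i)=\log z_i\to-\infty$, so \eqref{drop} gives $m_i'\leq1-c_1$ on $[\tau,\tau+1]$ for large $i$. This is a contradiction when $Ce^\tau<c_1$.
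\end{proof}

\step{Counting the points}
Fix a half-space model, an integer $k>2/\delta$, and $\eps=e^{-2L}/4$. A set of Euclidean diameter $d$ is covered by $N_1=N_1(\eps)$ sets of diameter at most $\eps d$. If $n>N_0N_1^k$, we therefore find sets $P=Q_0\supset\dots\supset Q_k$ whose Euclidean diameters satisfy $d_{j+1}\leq\eps d_j$, and such that $Q_k$ has more than $N_0$ points.

The points of $Q_k$ of height at least $d_k$ are within hyperbolic distance $1$ of each other. So some point of $Q_k$ has height less than $d_k$. We take the vertical line through it as our geodesic, and its foot as the origin. Each $Q_j$ then contains a point $p_j$ with $d_j/2\leq|p_j|\leq2d_j$, whence $t(p_j)-t(p_{j+1})\geq2L$. By Lemma \ref{far}, $m$ decreases by at least $(k+1)\delta>2$, which contradicts Lemma \ref{mono}. Hence $n\leq N_0N_1^k$, and the first statement is proved. \qed

\section{The proof for Bach-flat metrics}

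The argument has two stages. We first show that limit spaces have no singularities along lines or planes, by the blow-up along a slice that Cheeger and Naber \cite{CN} devised for two-sided Ricci bounds. We then count homology classes scale by scale, combining M.~Gromov's compression of balls \cite{Gr} with the induction on volume ratios of \cite{CN}. The harmonic radius used in \cite{CN} is not available here, because the conformal factor satisfies no equation. Its substitute is constructed in the appendix.

All manifolds are now closed, connected, oriented, Bach-flat and four-dimensional, with $\Ric\geq-3$. Let $\vartheta(x,r)$ be the volume of $B(x,r)$ divided by that of a ball of radius $r$ in $\Hy^4$. It is nonincreasing in $r$. A \emph{limit} is a pointed Gromov--Hausdorff limit $(X,x)$ of a sequence $(M_i,g_i,x_i)$ with $\vartheta(x_i,1)$ bounded away from zero. It is a \emph{model} if, in addition, $\Ric_{g_i}\geq-o(1)$. We pass to subsequences without mention.

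We use the following results of Cheeger and Colding \cite{CC1,CC2}. Volumes of balls converge, so that $\vartheta$ and the density $\Theta(z)=\lim_{r\to0}\vartheta(z,r)\in(0,1]$ are defined on $X$. Tangent cones of $X$ are models, and are metric cones over connected spaces. A model containing a line splits it off. A model in which $r^{-4}\vol B(x,r)$ is constant is a cone with vertex $x$, and it is $\R^4$ if the constant is the Euclidean one.

Finally, if a model splits off $\R^k$, the projection onto $\R^k$ is, on each ball, a limit of $\eps_i$-splitting maps with $\eps_i\to0$ (see also \cite[\S1]{CN}). Here a harmonic map $u:B(x,r)\to\R^k$ is \emph{$\eps$-splitting} if $|\nabla u|\leq1+\eps$ and the means of $|\langle\nabla u^a,\nabla u^b\rangle-\delta^{ab}|^2$ and of $r^2|\nabla du|^2$ are less than $\eps^2$.

\begin{theo}[Cheeger--Naber's slicing theorem \cite{CN}]\label{slice}
For each $\eps>0$ there is $\delta>0$ with the following property. Let $u:B(z,2)\to\R^2$ be a $\delta$-splitting map on a complete four-manifold with $\Ric\geq-\delta$, with $u(z)=0$. Then there is a subset $G$ of the unit disc, of area greater than $\pi-\eps$ and contained in $u(B(z,1))$, such that for all $y\in B(z,1)\cap u^{-1}(G)$ and $r\leq1$, some $T\in GL_2(\R)$ makes $T\circ u$ an $\eps$-splitting map on $B(y,r)$.
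\end{theo}

The next proposition is proved in the appendix.

\begin{prop}\label{radius}
Given $v>0$, there are $c,\eps>0$ such that, whenever $r\leq1$ and $\vartheta(x,r)\geq v$, the ball $U=B(x,cr)$ carries a positive continuous function $s$ with the properties below. We treat $s$ as a length when the metric is multiplied by a constant larger than $1$. A point $z$ of a limit $X$ is called \emph{charted} if $s_i(z_i)$ is bounded away from zero for some $z_i\to z$ and some such functions $s_i$, with $v$ fixed.

\textup{(a)} Any set of charted points has a neighbourhood which is a smooth oriented manifold with a conformal structure. Its relatively compact open subsets have embeddings $\Psi_i$ into $M_i$ which converge to the inclusion, and along which the conformal structures converge smoothly. Points of $M_i$ that converge to a point of such a subset eventually lie in the image of $\Psi_i$.

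\textup{(b)} If $X$ is a model that splits off a line, then near each charted point $X$ is a smooth Riemannian manifold in this conformal class. In particular it is Bach-flat there.

\textup{(c)} If $B(y,\rho)\subset U$, $\rho\leq\eps$ and $\vartheta(y,\rho)\geq1-\eps$, then $s(y)\geq\eps\rho$.
\end{prop}

Taking $v=1/2$, we obtain a universal $\eps_0>0$ such that every point outside
\[ \mathcal S=\{z\in X:\Theta(z)\leq1-\eps_0\} \]
is charted.

We shall also use the usual choice of base points. Let $\Sigma$ be a subset of $U$, let $y_0\in\Sigma$, and suppose that $\bar B(y_0,3Ks(y_0))\subset U$. Then there is $y\in\Sigma\cap B(y_0,2Ks(y_0))$ with
\begin{equation}\label{pick}
s(y)\leq s(y_0),\qquad s\geq\tfrac12s(y)\ \text{ on }\ \Sigma\cap B(y,Ks(y)).
\end{equation}
To find it, one moves to a point violating the second inequality for as long as there is one.

\step{Limits that split}
The Bach equation on a product leads to a concave function.

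\begin{lem}\label{concave}
Let $\kappa\in\{0,-1\}$, and let $S$ be a complete connected surface with Gauss curvature $K\geq|\kappa|$. If the product of $S$ with a surface of constant curvature $\kappa$ is Bach-flat, then $K=|\kappa|$.
\end{lem}

\begin{proof}
The product is locally K\"ahler. By A.~Derdzi\'nski \cite[Proposition 4]{D}, it is Bach-flat if and only if $2\nabla d\Scal+\Scal\cdot\Ric$ is a multiple of the metric. Since $\Scal=2(K+\kappa)$, comparing the two factors gives
\[ \nabla dK=-\tfrac12(K^2-\kappa^2)\,g_S . \]
Along each geodesic, $K$ is thus a nonnegative concave function on $\R$. It is constant, and so $K^2=\kappa^2$.
\end{proof}

Note that the smooth part of a model has nonnegative scalar curvature, because small balls have at most Euclidean volume.

\begin{prop}\label{split}
A model that splits off $\R^2$ is a smooth flat manifold. A model that is a cone and splits off a line is $\R^4$.
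\end{prop}

\begin{proof}
(1) Let $X=\R^2\times S$ and $z\in X$. By Proposition \ref{radius}(b) and Lemma \ref{concave}, it is enough to show that $z$ is charted along a subsequence. After a fixed rescaling, $s_i$ is defined on $B(z_i,2)$, where $z_i\to z$.

Let $u_i:B(z_i,2)\to\R^2$ be splitting maps converging to the projection, with $u_i(z_i)=0$. Let $G_i$ be given by Theorem \ref{slice}, with $\eps_i\to0$. The same theorem at a fixed scale $\rho$ shows that $u_i(B(z_i,\rho))$ has area at least $\pi\rho^2-o(1)$. Hence there are points $y_i\to z$ with $u_i(y_i)\in G_i$. Let $\Sigma_i$ be the level set of $u_i$ through $y_i$.

Suppose that $\sigma_i=s_i(y_i)\to0$. By \eqref{pick}, we may assume that $s_i\geq\sigma_i/2$ on $\Sigma_i\cap B(y_i,K_i\sigma_i)$, with $K_i\to\infty$. The spaces $(M_i,\sigma_i^{-2}g_i,y_i)$ converge to a model $X'$ with Euclidean volume growth.

Let $T_i$ be the matrix given by Theorem \ref{slice} at radius $\sigma_i$. For fixed $R$, an $o(1)$-splitting map on $B(y_i,R\sigma_i)$ restricts to one on $B(y_i,\sigma_i)$. So the matrix at radius $R\sigma_i$ differs from $T_i$ by an asymptotically orthogonal factor. It follows that $X'=\R^2\times S'$, and that $T_i(u_i-u_i(y_i))$ converges on every ball to the projection onto $\R^2$.

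The sets $\Sigma_i$ converge to a nonempty closed subset $\Sigma$ of $\{0\}\times S'$, all of whose points are charted. Near such a point, $X'$ is smooth and the projection is a submersion. This submersion is the uniform limit of the maps $T_i(u_i-u_i(y_i))\circ\Psi_i$. A degree argument on small transverse discs shows that each of its zeros is a limit of zeros of these maps. Thus $\Sigma$ is open in $\{0\}\times S'$, hence equal to it.

Consequently $S'$ is smooth, and flat by Lemma \ref{concave}. The volume growth forces $X'=\R^4$. Proposition \ref{radius}(c) with $\rho=2\sigma_i/\eps$ now gives $s_i(y_i)\geq2\sigma_i$ for large $i$, which is absurd.

(2) Let $X=\R\times C(Z)$. Off the axis, the tangent cones split off $\R^2$, so they are Euclidean by (1). The complement of the axis is therefore charted, hence smooth, oriented and Bach-flat. It is conformal to $\Hy^2\times Z$, and $Z$ is a closed orientable surface with $K\geq1$. By Lemma \ref{concave}, $Z$ is the unit sphere.
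\end{proof}

Looking at tangent cones, we deduce that $\Theta=1$ everywhere on a model that splits off a line, and away from the vertex on a model that is a cone.

It follows that, in any limit and for any $\lambda<1$, \emph{the set $\{\Theta\leq\lambda\}$ has no accumulation point}. Indeed, if points $z_k\neq z$ of this set tended to $z$, rescaling by $d(z,z_k)$ would produce a tangent cone with a point of density at most $\lambda$ at distance $1$ from the vertex.

\step{The third statement}
For $E\subset M$, let $\beta(E)$ be the rank of the map $H_2(E;\mathbb Q)\to H_2(M;\mathbb Q)$. One has $\beta(E)\leq\beta(E')$ whenever an isotopy of $M$ moves $E$ into $E'$. If a closed hypersurface $Y$ cuts an open set $E$ into two parts $E_1$ and $E_2$, the Mayer--Vietoris sequence gives
\begin{equation}\label{MV}
\beta(E)\leq\beta(E_1)+\beta(E_2)+b_1(Y).
\end{equation}

\begin{lem}\label{neck}
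Given $v>0$, the following holds for all small $\delta>0$. If $r\leq\delta^2$, $\vartheta(y,r/\delta)\geq v$ and $\vartheta(y,\delta r)-\vartheta(y,r/\delta)\leq2\delta$, then $\beta(B(y,2r))=\beta(B(y,r))$.
\end{lem}

\begin{proof}
A sequence of counterexamples with $\delta\to0$, rescaled so that $r=1$, converges to a model which is a cone. All its points except the vertex are charted. Choose a radial isotopy, supported in a compact annulus, that moves the ball of radius $3$ into the ball of radius $1/2$. Conjugate it by $\Psi_i$ and extend it by the identity. For large $i$ the result moves $B(y_i,2)$ into $B(y_i,1)$, a contradiction.
\end{proof}

\begin{prop}\label{local}
If $\vartheta(x,1)\geq v>0$, then $\beta(B(x,R))\leq C(v,R)$.
\end{prop}

\begin{proof}
It suffices to show that, for every limit $(X,x)$, the numbers $\beta(B(x_i,R))$ are bounded along a subsequence. Call $z\in X$ \emph{tame} if $\beta(B(z_i,r))$ is bounded along a subsequence for some $r>0$, where $z_i\to z$. Points outside $\mathcal S$ are tame, by Proposition \ref{radius}(a).

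(1) Suppose that all points of $X$ are tame, for every subsequence. Choose $R'>R$ such that the sphere of radius $R'$ misses $\mathcal S$. Around each of the finitely many points $z\in\mathcal S\cap B(x,R')$, take a small neighbourhood bounded by a closed hypersurface $Y_z\subset X\setminus\mathcal S$. The hypersurfaces $\Psi_i(Y_z)$ cut $B(x_i,R')$ into inner parts and an outer part. The inner parts have bounded $\beta$ by tameness. The outer part lies in the image under $\Psi_i$ of a fixed compact manifold with boundary. So \eqref{MV} bounds $\beta(B(x_i,R))$.

(2) Fix $v_0>0$, and take $\delta<\min(v_0,\eps_0)$ as in Lemma \ref{neck} for $v_0$. We show that all points of density at least $2v_0$, in all limits, are tame. We use descending induction on the density, in steps of $\delta$. Let then $z\in\mathcal S$ have density $\Theta\geq2v_0$, and assume that all points of density at least $\Theta+\delta$ are tame.

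Since $\Theta+\delta<1$, we can choose $r_0\leq\delta$ such that $\vartheta(z,r_0)>\Theta-\delta$ and $z$ is the only point of $\bar B(z,r_0)$ of density at most $\Theta+\delta$. Let $r_i>0$ be the smallest radius for which some $y_i\in\bar B(z_i,r_0)$ has $\vartheta(y_i,r_i)\leq\Theta+\delta$. By volume convergence, $r_i\to0$ and $y_i\to z$.

By the minimality of $r_i$, every point in the limit of $(M_i,r_i^{-2}g_i,y_i)$ has density at least $\Theta+\delta$. So (1) bounds $\beta(B(y_i,r_i/\delta))$. For large $i$ we also have $|\vartheta(y_i,r)-\Theta|\leq\delta$ on $[r_i,r_0]$. Lemma \ref{neck} then shows that $\beta(B(y_i,r))$ is constant for $r_i/\delta\leq r\leq\delta r_0$. Hence $z$ is tame. As $v_0$ was arbitrary, (1) applies to every limit.
\end{proof}

Under the hypotheses of the third statement, the Bishop--Gromov inequality bounds $\vartheta(x,1)$ from below, and $b_2(M)=\beta(B(x,D+1))$. That statement is proved. \qed

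\step{The second statement}
Here the manifold may be long and thin, and we show that its thin part is a tube. Assume that $\Ric>0$ and $\mathcal Y\geq y$. Let $\vartheta_0$ be the volume ratio relative to $\R^4$, and let $\rho(x)$ be the first radius with $\vartheta_0(x,\rho(x))=1/2$. Call a model \emph{normalized} if it is a limit of such manifolds and $\vartheta_0(x,1)=1/2$ at its base point.

\begin{lem}\label{tube}
A normalized model that contains a line is the product of $\R$ with a closed three-manifold $Z$.
\end{lem}

\begin{proof}
Such a model $X=\R\times Z$ is charted everywhere, hence smooth. By Proposition \ref{radius}(a), it inherits the conformally invariant inequality
\[ y\,\|\eta\|_{4}^2\leq\int\big(6|d\eta|^2+\Scal\,\eta^2\big),\qquad\eta\in C_c^\infty(X). \]
If $X$ were flat, this would give it Euclidean volume growth \cite{C}. It would then be $\R^4$, against the normalization. By Proposition \ref{split}, no normalized model splits off $\R^2$.

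Suppose that $Z$ contains a ray, and let $z_k$ be the point at distance $k$ on it. If $\rho(z_k)/k\to0$ along a subsequence, rescaling at $z_k$ by $\rho(z_k)$ gives a normalized model that splits off $\R^2$. Otherwise $X$ has Euclidean volume growth. Its cone at infinity is then a model that splits off a line, so it is $\R^4$, and $X$ is flat. Both cases are excluded.
\end{proof}

Let $\alpha:[0,L]\to M$ be a minimizing geodesic from $p$ to $q$, with $L=\diam M$, and put
\[ f=\tfrac12\big(d(p,\cdot)-d(q,\cdot)+L\big). \]
Then $f(\alpha(t))=t$ and $\{f<t\}\subset B(p,2t)$. We claim that there is $\eps=\eps(y)>0$ such that, if $\vartheta_0(p,t)\leq\eps$ and $\vartheta_0(q,L-t)\leq\eps$, then
\begin{equation}\label{slide}
\beta(\{f<t+\rho\})=\beta(\{f<t-\rho\}),\qquad\rho=\rho(\alpha(t)).
\end{equation}

Consider indeed a sequence satisfying these hypotheses with $\eps\to0$. From $B(\alpha(t),t)\subset B(p,2t)$ and the similar inclusion at $q$, we get $\rho\leq C\eps^{1/4}\min(t,L-t)$. Rescaled by $\rho$ at $\alpha(t)$, the manifolds therefore converge to a product $\R\times Z$ as in Lemma \ref{tube}. The functions $(f-t)/\rho$ converge to the first coordinate.

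Since $b_1(M)=0$, each cross-section $Y_\tau=\Psi_i(\{\tau\}\times Z)$ separates $M$. As $\alpha$ runs through the tube and is minimizing, $p$ and $q$ lie on opposite sides. If $x$ is on the side of $q$, a minimizing geodesic from $p$ to $x$ meets $Y_\tau$ at some point $x'$, and the triangle inequality gives $f(x)\geq f(x')$. In the same way, $f\leq\max_{Y_\tau}f$ on the side of $p$. An isotopy sliding $Y_2$ to $Y_{-2}$ thus moves $\{f<t+\rho\}$ into $\{f<t-\rho\}$ for large $i$. This proves the claim.

Suppose now that $b_2\to\infty$ along a sequence with $\Ric>0$ and $\mathcal Y\geq y$. By the third statement, $L^{-4}\vol M\to0$. Let $t_0<L/2$ be the first radius with $\vartheta_0(p,t_0)=\eps$. By \eqref{slide}, $\beta(\{f<t\})$ is constant for $t_0\leq t\leq L/2+\rho$, where now $\rho=\rho(\alpha(L/2))$. Proposition \ref{local}, applied to $t_0^{-2}g$, gives
\[ \beta(\{f<L/2+\rho\})\leq\beta(B(p,2t_0))\leq C . \]
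Exchanging $p$ and $q$ bounds $\beta(\{f>L/2-\rho\})$ as well. We cut $M$ along the cross-section $Y_0$ at $\alpha(L/2)$. Then \eqref{MV} gives $b_2(M)\leq2C+b_1(Z)$ along a subsequence, a contradiction. \qed

\step{The Corollary}
By S.-Y.~A.~Chang, M.~Gursky and P.~Yang \cite{CGY}, a conformal class with $\mathcal Y>0$ and $\mathcal K>0$ contains a metric of positive Ricci curvature. Evaluating $\mathcal K$ on a Yamabe minimizer gives $\mathcal Y^2\geq24a$. The second statement bounds $b_2(M)$, hence the Euler characteristic. The Gauss--Bonnet formula $8\pi^2\chi(M)=\frac14\int|W|^2+\mathcal K$ then bounds $\int|W|^2$, and the theorem of \cite{CQY} applies. \qed

\begin{rem}
Perelman's examples \cite{P} show that the third statement fails without the Bach equation. The lower bounds on the volume and on the Yamabe constant are needed too: A.~C.-P.~Chu and D.~Stern \cite{CS} have constructed positive Einstein metrics on connected sums of arbitrarily many copies of $\Sp^2\times\Sp^2$ (see also T.~Ozuch \cite{O}). A treatment of the collapsing case of the question of \cite{LNN} must therefore use more of self-duality than the Bach equation, as Lemma \ref{spheres} does.
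\end{rem}

\section*{Appendix}

We prove Proposition \ref{radius}. The function $s$ will be the curvature scale of a scalar-flat conformal metric, measured with the original metric.

\step{A scalar-flat gauge}
Let $r\leq1$ and $\vartheta(x,r)\geq v$. L.~Saloff-Coste's Sobolev inequality \cite{SC} gives $\|\eta\|_4^2\leq C(v)\int(|d\eta|^2+r^{-2}\eta^2)$ for $\eta\in C_c^\infty(B(x,r))$. On a much smaller ball, H\"older's inequality absorbs the term in $\eta^2$. So there are $c$ and $A$, depending only on $v$, such that
\begin{equation}\tag{A.1}\label{sob}
\|\eta\|_4^2\leq A\int\big(|d\eta|^2-2\eta^2\big),\qquad\eta\in C_c^\infty(B(x,2cr)).
\end{equation}
All constants below depend only on $v$.

Since $\Scal\geq-12$, the conformal Laplacian is positive on this ball. Solving a Dirichlet problem, we find a positive solution $w$ of $6\Delta w=\Scal\,w$ near the closure of $U=B(x,cr)$. The metric $\hat g=w^2g$ is scalar-flat and Bach-flat. By conformal invariance, it satisfies $\|\eta\|_4^2\leq A\int|d\eta|^2$ on $U$.

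For $y\in U$, let $\hat r(y)$ be the supremum of the radii $\rho$ such that the $\hat g$-ball of radius $\rho$ at $y$ is relatively compact in $U$ and has curvature bounded by $\rho^{-2}$. This is a positive continuous function. The Sobolev inequality bounds the volume ratios of these balls from below \cite{C}, hence also the injectivity radius in units of $\hat r$ \cite{CGT}. By Tian and Viaclovsky \cite[Theorem 3.1]{TV1}, a scalar-flat Bach-flat metric with bounded Sobolev constant, whose curvature is small in $L^2$ on a ball, satisfies scale-invariant bounds on all derivatives of the curvature on the half ball.

Hence there is $\iota>0$ with the following property. For $0<\lambda\leq\iota\hat r(y)$, normal coordinates of $\lambda^{-2}\hat g$ at $y$ give an oriented embedding $\Phi$ of the Euclidean ball $\B_4$ into $U$. The coefficients of $\gamma=\lambda^{-2}\Phi^*\hat g$ satisfy $\frac12\leq(\gamma_{ab})\leq2$, and they are uniformly bounded in every $C^k$. We write
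\[ \Phi^*g=\varphi^2\gamma,\qquad\sigma=\min_{\bar\B_1}\varphi , \]
and call $\Phi$ a chart of \emph{size} $\sigma$. We define $s(y)$ to be the size obtained for $\lambda=\iota\hat r(y)$. The size is continuous in $\lambda$ and tends to $0$ with it. So there is a chart at $y$ of any size up to $s(y)$.

\begin{lem}\label{gehring}
There are $p>4$ and $C$ such that, in every chart, $\|\varphi\|_{L^p(\B_1)}\leq C\sigma$ and $\|d\log\varphi\|_{L^2(\B_1)}\leq C$.
\end{lem}

\begin{proof}
In the chart, \eqref{sob} implies $(\int\eta^4\varphi^4)^{1/2}\leq A\int|d\eta|^2\varphi^2$, where norms and integrals refer to $\gamma$. Taking cut-off functions for $\eta$, we obtain
\[ \Big(\frac1{|B|}\int_B\varphi^4\Big)^{1/4}\leq C\Big(\frac1{|2B|}\int_{2B}\varphi^2\Big)^{1/2} \]
for every Euclidean ball $B$ with $2B\subset\B_4$. In such a reverse H\"older inequality, the exponent on the left can be raised slightly, by Gehring's lemma \cite[Chapter V]{Gi}. The one on the right can be lowered at will \cite{IN}. Thus, for some $p>4$,
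\[ \|\varphi\|_{L^p(\B_3)}\leq C(\vol_gU)^{1/4}\leq C,\qquad\|\varphi\|_{L^p(\B_1)}\leq C\|\varphi\|_{L^1(\B_2)} . \]

Because $\gamma$ is scalar-flat and $\Scal_g\geq-12$, we also have
\begin{equation}\tag{A.2}\label{super}
\Delta_\gamma\varphi\leq2\varphi^3 .
\end{equation}
The potential $2\varphi^2$ is bounded in $L^{p/2}(\B_3)$, and $p/2>2$. The weak Harnack inequality \cite{T} therefore gives $\|\varphi\|_{L^1(\B_2)}\leq C\sigma$, which proves the first estimate. Testing \eqref{super} with $\eta^2/\varphi$ proves the second.
\end{proof}

The estimates of the lemma and \eqref{super} remain true when $g$ is multiplied by a constant larger than $1$.

\step{Proof of \textup{(a)}}
Distance functions of $g$ have $\gamma$-gradient at most $\varphi$. Morrey's inequality and the bound $\varphi\geq\sigma$ give
\[ C^{-1}\sigma|a-b|\leq d_g(\Phi(a),\Phi(b))\leq C\sigma|a-b|^{1-4/p},\qquad a,b\in\B_{1/2}. \]
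Moreover, the image of a ball of radius $\rho$ contained in $\B_{1/2}$ contains a $g$-ball of radius $\sigma\rho/C$ about the image of its centre.

At a charted point $z$, take charts $\Phi_i$ of a fixed size. They subconverge uniformly to a homeomorphism from $\B_{1/2}$ onto an open neighbourhood of $z$. We may assume that $\gamma_i\to\gamma$ smoothly. By Lemma \ref{gehring} and Rellich's theorem, we may also assume that $\varphi_i\to\varphi$ in $L^4$.

Let $T_i$ be the transition maps between two such sequences of charts. They converge locally uniformly to a homeomorphism, and $T_i^*\gamma_i'=\psi_i^2\gamma_i$ for some positive functions $\psi_i$. These functions are $\gamma_i$-harmonic, because both metrics are scalar-flat. They are bounded in $L^4$, and they cannot tend to zero on an open set because the limit of $T_i$ is injective. By Harnack's inequality they subconverge smoothly to a positive function. Thus the $T_i$ are isometries between smoothly convergent metrics, and they converge smoothly.

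The limit charts therefore form an oriented smooth atlas, in which the metrics $\gamma$ define a conformal structure. The embeddings $\Psi_i$ are obtained from finitely many of the $\Phi_i$ by the usual patching of charts with convergent transition maps, see the proof of \cite[Theorem 11.3.6]{Pe}. \qed

\step{Proof of \textup{(b)}}
Let $u_i$ be splitting functions for the line, and consider the vector fields $\xi_i=\nabla^{g_i}u_i$ in the charts $\Phi_i$. They are bounded, since $|\xi_i|_{\gamma_i}=|du_i|_{g_i}/\varphi_i$. The trace-free part of $\mathcal L_{\xi_i}\gamma_i$ has $\gamma_i$-norm at most $2|\nabla du_i|_{g_i}$. As $\varphi_i$ is bounded below, it tends to zero in $L^2(\gamma_i)$.

The conformal Killing operator has injective symbol. Hence $\xi_i$ subconverges in $L^2_{\rm loc}$ to a smooth conformal Killing field $\xi$ of $\gamma$. Since $|du_i|_{g_i}\to1$ in $L^2$, we get
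\[ \varphi=|\xi|_\gamma^{-1}\quad\text{almost everywhere}. \]
A zero of $\xi$ would prevent $\varphi$ from lying in $L^4$. Therefore $\varphi$ is smooth.

It remains to identify the distance of $X$ with that of $\varphi^2\gamma$. Distance functions of $X$ have $\gamma$-gradient at most $\varphi$, so $d_X\leq d_{\varphi^2\gamma}$. For the opposite inequality, \eqref{super} and Kato's inequality give $\Delta_{\gamma_i}(\varphi-\varphi_i)_+\geq-C$ locally, with $C$ independent of $i$. These functions tend to zero in $L^4$. By the mean value inequality on small balls, they tend to zero locally uniformly. So $g_i\geq(1-o(1))\varphi^2\gamma$, and $d_X\geq d_{\varphi^2\gamma}$ locally. \qed

\step{Proof of \textup{(c)}}
We follow the scheme of Anderson's $\eps$-regularity theorem \cite{A1}. Suppose that (c) fails for a sequence $\eps_i\to0$. Apply \eqref{pick} with $\Sigma=U_i$ and $K_i=\eps_i^{-1/2}$. We obtain points $y_i$, at distance $o(\rho_i)$ from the original centres, such that $\sigma_i=s_i(y_i)=o(\rho_i)$ and $s_i\geq\sigma_i/2$ on $B(y_i,K_i\sigma_i)$.

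Since $\vartheta(y_i,\rho_i)\to1$, the spaces $(M_i,\sigma_i^{-2}g_i,y_i)$ converge to $\R^4$, and all points of the limit are charted. At $y_i$ we use the chart with $\lambda=\iota\hat r_i(y_i)$, which now has size $1$. In every chart, $\gamma_i$ is a constant multiple of $\hat g_i$. By the proof of (a), the ratios of these constants on overlaps have positive limits. By (a) and (b), the metrics $\hat r_i(y_i)^{-2}\Psi_i^*\hat g_i$ therefore converge smoothly on compact sets to a scalar-flat metric $w_\infty^2\,g_{\R^4}$ on the whole of $\R^4$.

The function $w_\infty$ is positive and harmonic, hence constant. The limit metric is thus complete and flat. For large $i$, the $\hat g_i$-ball of radius $2\hat r_i(y_i)$ at $y_i$ is then relatively compact in $U_i$, with curvature less than $(2\hat r_i(y_i))^{-2}$. This contradicts the definition of $\hat r_i$. \qed

\end{document}
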